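\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[equation]{Fact}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title[]{On the higher syzygies of invariant differential operators on vector fields on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
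The invariant multilinear differential operators from vector fields on the line to functions, to vector fields, or to higher contravariant tensors form right modules over the Lie operad. We prove that every syzygy module of these modules is finitely generated, and that the generators of the $i$-th one have a number of arguments bounded linearly in $i$. We also identify the spaces of minimal generators with cohomology groups of homogeneous vector bundles on projective space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\kk$ be a field of characteristic zero and $W=\kk[z]\partial$ the Lie algebra of polynomial vector fields on the line. For an integer $k\geq 0$, let $F_k=\kk[z]\partial^{\otimes k}$ be the $W$-module with action
\[
(x\partial)\cdot (f\partial^{\otimes k})=(xf'-kx'f)\,\partial^{\otimes k}.
\]
Thus $F_0$ consists of functions and $F_1=W$. We write $\cW_k(n)$ for the space of $W$-equivariant $n$-linear differential operators $W^{n}\to F_k$.

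One may permute the arguments of such an operator, or substitute a bracket for one of them. This makes $\cW_k=\{\cW_k(n)\}_{n\ge0}$ a right module over the operad $\Lie$. It therefore has a minimal free resolution
\begin{equation}\label{eqn:res}
\cdots\longrightarrow T^k_2\circ\Lie\longrightarrow T^k_1\circ\Lie\longrightarrow T^k_0\circ\Lie\longrightarrow \cW_k\longrightarrow 0,
\end{equation}
where each $T^k_i(n)$ is a finite-dimensional representation of the symmetric group $S_n$. Here $T^k_0$ consists of the generators, $T^k_1$ of the relations, $T^k_2$ of the relations among relations, and so on. The \emph{finiteness problem for syzygies} asks whether, for every $i$, the space $T^k_i(n)$ vanishes for large $n$.

For $k=1$, the first two cases of this problem go back to the work of Kirillov--Kontsevich--Molev (\cite{KKM}) and Razmyslov (\cite{Raz}). The case $i=0$ was settled recently by Dotsenko--Mashurov--Sartayev (\cite{DMS}), who proved that every element of $\cW_1$ is a Lie polynomial. Hence $\cW_1$ is the operad of the variety of Lie algebras generated by $W$, and the case $i=1$ is the finite basis problem for the identities of $W$. Related homology, with the number of arguments fixed, was studied by Feigin--Fuchs (\cite{FF}) and Feigin--Kanel-Belov--Khoroshkin (\cite{FKK}).

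We know of no earlier finiteness result for $i\geq2$. Finiteness in one degree does not formally imply finiteness in the next, because free right $\Lie$-modules of finite rank are not known to be noetherian. For the module $\Lie$ itself, this is Specht's problem for Lie algebras in characteristic zero. Our main result solves the finiteness problem in all degrees at once.

\begin{thm}\label{thm:main}
For all $k\geq0$ and $i\geq 0$, we have
\[
T^k_i(n)=0\qquad\text{for } n>9i+2k+12 .
\]
For $k=1$, we have $T^1_i(n)=0$ for $n>9i+8$. In particular, every term of \eqref{eqn:res} is finitely generated.
\end{thm}

The proof rests on a formula for the spaces $T^k_i(n)$. Let $V$ be a vector space of dimension $N$, put $\PP=\operatorname{Proj}\Sym(V)$, and define the bundle $R$ by the exact sequence
\[
0\to R\to V\otimes\cO\to\cO(1)\to0 .
\]

\begin{thm}\label{thm:BWB}
For $k\ge 0$ and $n\geq0$, there is a $GL(V)$-homogeneous vector bundle $\cE^k_n$ on $\PP$ with the following properties.
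\begin{enumerate}
\item It has an equivariant filtration whose associated graded bundle is
\begin{equation}\label{eqn:gr}
\bigoplus\ \cO(k-p)\otimes\Lambda^{p_2}(\Lambda^2R)\otimes\Sym^{p_3}(\Lambda^3R)\otimes\Lambda^{p_4}(\Lambda^4R)\otimes\cdots .
\end{equation}
The sum runs over $p_2,p_3,\ldots\geq0$ with $\sum_m(m-1)p_m=n-k$, and $p=\sum_m p_m$.
\item If $N\geq 2n+2$, then for all $i\geq 0$ there is a $GL(V)$-isomorphism
\[
T^k_i(n)\otimes_{S_n}V^{\otimes n}\simeq H^{\,n-k-i}(\PP,\cE^k_n).
\]
\end{enumerate}
\end{thm}

The Borel--Weil--Bott theorem applied to \eqref{eqn:gr} does not yet give Theorem \ref{thm:main}. It leaves infinite families of Young diagrams, with a bounded number of rows and an arbitrarily long first row. We exclude these by taking $N$ small and working on a second projective space.

We do not expect the constants in Theorem \ref{thm:main} to be sharp, and we do not try to list the syzygies for small $i$. Operators with values in covariant tensors ($k<0$) and vector fields in several variables are not covered.

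Three ingredients of the proof come from elsewhere. The complex of Section \ref{subsec:A} is a variant of the derived commuting scheme of \cite{BFPRW}. Computing syzygies by Bott's theorem is the method of Kempf, Lascoux and Weyman (\cite{Wey}). Controlling local cohomology along an unstable locus by weights is an idea of Teleman (\cite{Tel}).

The paper is organized as follows. In Section \ref{sec:Koszul} we write down an explicit complex attached to $\cW_k$. In Section \ref{sec:bundle} we localize it on $\PP$ and construct $\cE^k_n$. In Section \ref{sec:Bott} we apply Bott's theorem and prove Theorem \ref{thm:BWB}. In Section \ref{sec:rows} we treat diagrams with a bounded number of rows and prove Theorem \ref{thm:main}.

\section{Invariant operators and the Koszul complex}\label{sec:Koszul}

In this section we translate the problem into a computation in a free graded-commutative algebra. We fix $k\geq0$ throughout. Complexes are graded homologically, and the number of arguments is called the \emph{arity}.

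\subsection{Right modules over the Lie operad}

We refer to \cite{Fre,LV} for the notions used here. A sequence $M=\{M(n)\}$ of representations of the groups $S_n$ is identified with the functor
\[
M(V)=\bigoplus_nM(n)\otimes_{S_n}V^{\otimes n}
\]
on graded vector spaces.

Let $\mathcal L(V)$ be the cobar construction on the Chevalley--Eilenberg coalgebra of the abelian Lie algebra $V$. This is the free graded Lie algebra on the spaces $\Lambda^lV$, $l\geq1$, placed in degree $l-1$. Its differential is given by the coproduct of $\Lambda V$. Since $\Lie$ is Koszul, the projection $\mathcal L(V)\to V$ is a quasi-isomorphism. For a right $\Lie$-module $M$, we set
\[
\Kos(M)(V)=M\circ_{\Lie}\mathcal L(V)=M\Big(\bigoplus_{l\geq1}\Lambda^lV[l-1]\Big).
\]
The functor $\Kos$ is exact, and $\Kos(X\circ\Lie)(V)=X(\mathcal L(V))$ is quasi-isomorphic to $X(V)$. Hence $H_i(\Kos(M))$ is the space of generators of the $i$-th term in the minimal resolution of $M$. For a complex $C$ of right modules, $\Kos(C)$ denotes the total complex.

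\begin{lem}\label{lem:Nak}
Let $C$ be a complex of right $\Lie$-modules that is concentrated in degrees $\leq0$ and finite-dimensional in each arity. Suppose that $H_i(\Kos(C))=0$ for all $i<0$. Then $H_i(C)=0$ for all $i<0$. Consequently $H_i(\Kos(C))\simeq H_i(\Kos(H_0(C)))$ for all $i$.
\end{lem}

\begin{proof}
The module $H_0(C)$ is a subcomplex of $C$, and $C'=C/H_0(C)$ has homology only in negative degrees. Assume that this homology is not zero, and let $n$ be the least arity in which it occurs.

The arity $n$ part of $\Kos(C')$ has a finite filtration with quotients of the form $C'(m)\otimes_{S_m}X_m$ for $m\leq n$, where $X_m$ has zero differential. The quotients with $m<n$ are acyclic, and the one with $m=n$ is $C'(n)$. So $H_i(\Kos(C'))\neq0$ for some $i<0$. This contradicts the exact sequence
\[
0=H_i(\Kos(C))\to H_i(\Kos(C'))\to H_{i-1}(\Kos(H_0(C)))=0 .
\]
The last assertion follows from the exactness of $\Kos$.
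\end{proof}

\subsection{Duality between invariant operators and invariant functionals}

Put $e_j=z^{j+1}\partial$ for $j\geq-1$, so that $[e_r,e_s]=(s-r)e_{r+s}$. Let $L_1$ be the span of the $e_j$ with $j\geq1$. We write $W^\vee$ and $L_1^\vee$ for the spans of the corresponding dual vectors $e_j^*$, and we give $e_j^*$ the \emph{weight} $j$.

The spaces $D(n)=(W^\vee)^{\otimes n}$ form a right $\Lie$-module $D$ under substitution of brackets. This structure preserves weights and commutes with the action of $L_1$. The next lemma is the classical duality between invariant differential operators and singular vectors.

\begin{lem}\label{lem:duality}
Evaluation at $z=0$ identifies $\cW_k$ with the submodule of $L_1$-invariants of weight $-k$ in $D$.
\end{lem}

\begin{proof}
An $n$-linear differential operator $\Phi$ commutes with $e_{-1}$ exactly when it has constant coefficients. Evaluation at $0$ identifies such operators with elements $\varphi\in D(n)$. The expression
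\[
x\cdot\Phi(x_1,\ldots,x_n)-\sum_t\Phi(x_1,\ldots,[x,x_t],\ldots,x_n)
\]
again has constant coefficients. So it vanishes identically if and only if its value at $0$ vanishes for each $x=e_j$. For $j=0$ this says that $\varphi$ has weight $-k$, and for $j\geq1$ it says that $e_j\varphi=0$.
\end{proof}

Let $C$ be the part of total weight $-k$ of the Chevalley--Eilenberg complex $\Lambda(L_1^\vee)\otimes D$, with $\Lambda^r(L_1^\vee)$ placed in degree $-r$. It is a complex of right modules, and $H_0(C)=\cW_k$ by Lemma \ref{lem:duality}. It is finite-dimensional in each arity, since the weights of $D(n)$ are at least $-n$ and have finite multiplicities.

\subsection{The algebra $\cA$}\label{subsec:A}

We now describe $K:=\Kos(C)(V)$ explicitly. It is the weight $-k$ part of the free graded-commutative algebra $\cA$ on generators $y_j(\omega)$, linear in $\omega\in\Lambda^lV$, where
\[
(j\geq-1,\ l\geq1)\qquad\text{or}\qquad(j\geq1,\ l=0).
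\]
The generator $y_j(\omega)$ has degree $l-1$, weight $j$, and arity $l$. We call $j+l$ its \emph{height}. The generators with $l=0$ are those of $\Lambda(L_1^\vee)$.

Let $v_1,\ldots,v_N$ be a basis of $V$, and let $\theta^1,\ldots,\theta^N$ be the dual basis, placed in degree $-1$. Put $y_{-1}(1)=y_0(1)=0$ and
\[
Y_j=\sum_{I\subset\{1,\ldots,N\}}\theta^I\,y_j(v_I)\ \in\ \Lambda(V^*)\otimes\cA .
\]
The differential of $\cA$ is the derivation defined by the Maurer--Cartan equation
\begin{equation}\label{eqn:MC}
dY_j=-\sum_{\substack{r+s=j\\ -1\leq r<s}}(s-r)\,Y_rY_s .
\end{equation}
It preserves weight, arity and height. We write $K_n$ for the arity $n$ part of $K$.

Two families of generators of degree $0$ will be singled out:
\[
a(v)=y_{-1}(v),\qquad b(v)=y_0(v)\qquad(v\in V).
\]
They stand for the value and the first derivative of a vector field at the origin. The $a(v)$ are cycles of height $0$. Every other generator has positive height.

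\section{Localization on projective space}\label{sec:bundle}

The purpose of this section is to show that $K_n$ has only one homology sheaf after localization with respect to the variables $a(v)$. From now on $N\geq2$.

\subsection{Complexes of graded free modules}

Let $F$ be a complex of finitely generated graded free modules over a polynomial ring in $N$ variables. Let $\widetilde F$ be the associated complex of sheaves on $\PP^{N-1}$. We write $F^{(t)}$ for the part of $F$ of internal degree $t$, and $F'^{(t)}$ for the complex obtained by applying $H^{N-1}$ to each term of $\widetilde F(t)$.

\begin{lem}\label{lem:Cech}
For all $h$ and $t$, there is an exact sequence
\[
H_{h+N}(F'^{(t)})\to H_h(F^{(t)})\to \mathbb H^{-h}(\PP^{N-1},\widetilde F(t))\to H_{h+N-1}(F'^{(t)}).
\]
\end{lem}

\begin{proof}
The terms of $\widetilde F(t)$ have cohomology only in degrees $0$ and $N-1$, and their global sections form $F^{(t)}$. So the hypercohomology spectral sequence has two rows. It converges because the standard \v Cech complex has finite length.
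\end{proof}

\subsection{The bundle $\cE^k_n$}

Write $\cA=S\otimes\cU$, where $S=\Sym(V)$ is generated by the $a(v)$ and $\cU$ by the remaining generators. The part of $\cA$ of height $n-k$ is a bounded complex of finitely generated free $S$-modules, graded by minus the weight. Its component of weight $-k$ is $K_n$. We thus obtain a complex $\cK_n$ of homogeneous bundles on $\PP$ whose complex of global sections is $K_n$. Its terms are the sums of the bundles
\[
u\otimes\cO(k+\wt u),
\]
where $u$ runs over the monomials of $\cU$ of height $n-k$.

\begin{prop}\label{prop:bundle}
The complex $\cK_n$ has homology only in degree $n-k$. Its homology sheaf $\cE^k_n$ in that degree has an equivariant filtration with associated graded bundle \eqref{eqn:gr}.
\end{prop}

\begin{proof}
Filter $\cK_n$ by the number of factors of $u$. A term of \eqref{eqn:MC} preserves this number if it contains a factor $a(v)$, and raises it by one otherwise. Hence the associated graded differential is the derivation
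\[
d_0\,y_j(\omega)=\pm(j+2)\,y_{j+1}(\iota_a\omega).
\]
Here $\iota_a$ is contraction with the tautological map $V\otimes\cO\to\cO(1)$, and the sign depends only on $j$ and $l$.

For $m\geq2$, the generators of height $m-1$ therefore form the complex
\[
\mathcal N_m:\quad\Lambda^mV\otimes\cO(-1)\to\Lambda^{m-1}V\otimes\cO\to\cdots\to\Lambda^0V\otimes\cO(m-1),
\]
in degrees $m-1,\ldots,-1$. Since $j+2\neq0$, this is a truncated Koszul complex. It is exact except at the left end, where the kernel is $\Lambda^mR\otimes\cO(-1)$.

The associated graded complex of $\cK_n$ is the part of height $n-k$ of $\cO(k)\otimes\Sym\big(\bigoplus_m\mathcal N_m\big)$, where $\Sym$ is taken in the graded sense. The complexes $\mathcal N_m$ split locally, and $\kk$ has characteristic zero. So the homology is the part of height $n-k$ of
\[
\cO(k)\otimes\Sym\Big(\bigoplus_{m\geq2}\Lambda^mR\otimes\cO(-1)[m-1]\Big).
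\]
Here degree and height coincide, so this homology is concentrated in degree $n-k$. It equals \eqref{eqn:gr}. The spectral sequence of the filtration therefore degenerates.
\end{proof}

Let $K'_n$ be the complex obtained by applying $H^{N-1}$ to the terms of $\cK_n$. Lemma \ref{lem:Cech} and Proposition \ref{prop:bundle} give a $GL(V)$-equivariant exact sequence
\begin{equation}\label{eqn:LES}
H_{i+N}(K'_n)\to H_i(K_n)\to H^{n-k-i}(\PP,\cE^k_n)\to H_{i+N-1}(K'_n).
\end{equation}
A monomial $u$ of height $n-k$ has at most $n-k$ factors, so $k+\wt u\geq-n$. Hence $K'_n=0$ when $N>n$, and
\begin{equation}\label{eqn:iso}
H_i(K_n)\simeq H^{n-k-i}(\PP,\cE^k_n)\qquad\text{for $N>n$ and all $i\in\mathbb Z$.}
\end{equation}

\section{Application of the Borel--Weil--Bott theorem}\label{sec:Bott}

In this section we take $N\geq2n+2$ and determine which irreducible representations can occur in \eqref{eqn:iso}. For a partition $\mu$, we write $\Sch_\mu$ for the Schur functor and $\mu'$ for the transposed partition.

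\subsection{Two classical facts}

For the following statements see \cite[Ch.~4]{Wey} and \cite[Sect.~2.3]{Wey}, respectively.

\begin{fact}[Bott]\label{fact:Bott}
Let $\mu$ have at most $N-1$ rows, let $t\in\mathbb Z$, and let $0\le q\le N-1$. Then $H^q(\PP,\cO(t)\otimes\Sch_\mu R)$ vanishes unless the sequence
\[
\lambda=(\mu_1-1,\ldots,\mu_q-1,\ t+q,\ \mu_{q+1},\ldots,\mu_{N-1})
\]
is non-increasing. In that case it is the irreducible $GL(V)$-module of highest weight $\lambda$.
\end{fact}

\begin{fact}[Littlewood]\label{fact:Little}
The constituents of $\Lambda^{c}(\Lambda^2R)$ are the $\Sch_\nu R$ for which $\nu$ has Frobenius form $(\alpha_1-1,\ldots,\alpha_r-1\,|\,\alpha_1,\ldots,\alpha_r)$, where $\alpha_1>\cdots>\alpha_r\geq1$ and $\sum_t\alpha_t=c$.
\end{fact}

For such a non-empty $\nu$, we have $\nu_1=\alpha_1$ and $\nu'_1=\alpha_1+1$. Moreover $\nu'_2=\alpha_2+2$ if $r\geq2$, and $\nu'_2\leq1$ otherwise. Thus in all cases
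\begin{equation}\label{eqn:nu}
\nu'_1\leq\nu_1+1,\qquad \nu'_1+\nu'_2\leq c+3 .
\end{equation}

\subsection{The possible Young diagrams}

\begin{prop}\label{prop:shapes}
Suppose that $\Sch_\lambda V$ occurs in $H^{n-k-i}(\PP,\cE^k_n)$ for some $i\in\mathbb Z$. Then $i\geq0$, and at least one of the following holds.
\begin{enumerate}
\item[(a)] $n\leq2i+2k$.
\item[(b)] $n\leq(7i+k+7)/2$.
\item[(c)] $i\geq k$, and $\lambda$ has at most $2i-k+3$ rows.
\end{enumerate}
\end{prop}

\begin{proof}
Put $q=n-k-i$. By Proposition \ref{prop:bundle}, we have $\Sch_\lambda V=H^q(\PP,\cO(k-p)\otimes\Sch_\mu R)$ for a constituent of one of the summands in \eqref{eqn:gr}. Put $E=\sum_m(m-2)p_m$. Then
\[
|\mu|=2p+E,\qquad n=k+p+E,\qquad 0\le p-p_2\leq E .
\]
By the Littlewood--Richardson rule, the diagram $\mu$ contains a diagram $\nu$ as in Fact \ref{fact:Little} with $c=p_2$.

Put $s=k-p+q$. Since $|\mu|\leq2n$ and $N\geq 2n+2$, we have $\mu_{N-1}=0$. As $k-p\geq-n$, Fact \ref{fact:Bott} excludes $q=N-1$. It then gives
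\[
\mu_1\geq\cdots\geq\mu_q\geq s+1,\qquad s\geq\mu_{q+1}\geq0 .
\]
The definitions yield
\begin{equation}\label{eqn:num}
q=p+s-k,\qquad E=i+s-k,\qquad n=i+p+s .
\end{equation}
The inequality $q(s+1)\leq|\mu|$ now reads
\begin{equation}\label{eqn:key}
(s-1)p+s(s-k)\leq i .
\end{equation}
If $s\leq k$, then $i=E+k-s\geq0$. If $s>k$, then $s\geq1$, and \eqref{eqn:key} gives $i>0$. This proves the first assertion. For the second we distinguish three cases.

\smallskip
\emph{Case $s\geq2$.} Inequality \eqref{eqn:key} is equivalent to $(s-1)(p+s)\leq i+s(k-1)$. Hence $p+s\leq i+2k$, and (a) follows from \eqref{eqn:num}.

\smallskip
\emph{Case $s=1$.} The first two columns of $\mu$ contain at least $2q$ boxes. So the number $\tau$ of boxes of $\mu$ outside these columns satisfies
\[
\tau\leq2p+E-2q=i+k-1 .
\]
We have $\nu_1\leq\tau+2$, and hence $\nu'_1\leq\tau+3$ by \eqref{eqn:nu}. It follows that $2p_2=|\nu|\leq2(\tau+3)+\tau$. Therefore
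\[
p\leq p_2+E\leq\frac{3(i+k-1)+6}{2}+(i+1-k)=\frac{5i+k+5}{2},
\]
and (b) follows from \eqref{eqn:num}.

\smallskip
\emph{Case $s=0$.} Here $E=i-k$, so $i\geq k$. The diagram $\mu$ has exactly $q=p-k$ rows, and $\lambda$ is obtained from $\mu$ by deleting the first column. Thus $\lambda$ has $\mu'_2$ rows. By \eqref{eqn:nu},
\[
\mu'_1+\mu'_2\leq\nu'_1+\nu'_2+|\mu|-|\nu|\leq p+3+E+(p-p_2)\leq p+3+2E .
\]
Hence $\mu'_2\leq k+3+2E=2i-k+3$, which is (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BWB}]
Part (1) is Proposition \ref{prop:bundle}. By \eqref{eqn:iso} and Proposition \ref{prop:shapes}, the complex $\Kos(C)$ has no homology in negative degrees. Lemma \ref{lem:Nak} therefore gives
\begin{equation}\label{eqn:TK}
T^k_i(n)\otimes_{S_n}V^{\otimes n}\simeq H_i(K_n)\qquad\text{for $V$ of any finite dimension.}
\end{equation}
Together with \eqref{eqn:iso}, this proves (2).
\end{proof}

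\begin{ex}
Let $k=1$ and $n=5$. Only two summands of \eqref{eqn:gr} have cohomology. The summand $\cO(-2)\otimes\Lambda^2(\Lambda^2R)\otimes\Lambda^3R$ contributes $\Sch_{(2,1,1,1)}V\oplus\Lambda^5V$ to $H^3$, and $\cO(-1)\otimes\Lambda^2R\otimes\Lambda^4R$ contributes $\Lambda^5V$ to $H^2$. The type $(2,1,1,1)$ cannot cancel, so it occurs once in $T^1_1(5)$. This agrees with the classical standard identity of degree five in $W$, which has this type.
\end{ex}

\section{Diagrams with a bounded number of rows}\label{sec:rows}

It remains to bound $n$ in case (c) of Proposition \ref{prop:shapes}. For this we fix $N\geq2$ and let $n$ grow, so that the complex $K'_n$ in \eqref{eqn:LES} no longer vanishes. Our goal is Proposition \ref{prop:fixedN}.

\subsection{A complex of free modules over the first derivatives}

Put $a_t=a(v_t)$ and $b_t=b(v_t)$. Let
\[
J=\bigoplus_{m\in\mathbb Z}H^{N-1}(\PP,\cO(m))=(a_1\cdots a_N)^{-1}\,\kk[a_1^{-1},\ldots,a_N^{-1}]
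\]
be the top local cohomology module of $S$. Each $a_t^{-1}$ has weight $1$ and arity $-1$. Then $K'=\bigoplus_nK'_n$ is the weight $-k$ part of $J\otimes_S\cA=J\otimes\cU$.

Filter $K'$ by the sum of the weights of those factors $y_j(\omega)$ for which $j\geq1$. The terms $Y_{-1}Y_s$ of \eqref{eqn:MC} with $s\geq1$ raise this sum by one, and all other terms preserve it. Let $\bar d$ be the differential obtained by deleting the former terms, and put $F=(K',\bar d)$. Since each $K'_n$ is finite-dimensional,
\begin{equation}\label{eqn:FK}
H_h(F^{(n)})=0\quad\Longrightarrow\quad H_h(K'_n)=0,
\end{equation}
where $F^{(n)}$ is the part of $F$ of arity $n$.

All the generators $y_0(\omega)$ are cycles for $\bar d$. Hence $F$ is a complex of free modules over $B=\kk[b_1,\ldots,b_N]$, graded by arity.

\begin{lem}\label{lem:count}
For each $h$, the $B$-module $F_h$ has a finite basis consisting of elements of arity at most $3h-2N-k+3$.
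\end{lem}

\begin{proof}
A basis is formed by the products $\epsilon u$ of degree $h$ and weight $-k$, where $\epsilon$ is a monomial of $J$ and $u$ is a monomial of $\cU$ without factors $b_t$. Sort the factors of $u$ into four kinds:
\begin{itemize}
\item $f_-$ factors of weight $-1$, each of degree at least $1$;
\item $f_0$ factors of weight $0$, each of degree at least $1$;
\item $f_+$ factors of positive weight and non-negative degree;
\item $g$ factors $y_j(1)$, of degree $-1$.
\end{itemize}
The factors of the last kind are odd, so their weights are distinct positive integers. Since $\wt\epsilon\geq N$, comparison of degrees and of weights gives
\[
f_-+f_0\leq h+g,\qquad f_++\tfrac12g(g+1)\leq f_--N-k .
\]
The total number $f$ of factors of $u$ therefore satisfies
\[
f\leq2(h+g)-N-k-\tfrac12g(g+1)+g=2h-N-k+\tfrac12g(5-g)\leq2h-N-k+3 .
\]
The arity of $u$ is $h+f$, and that of $\epsilon$ is at most $-N$. This gives the stated bound. The basis is finite because $f$ is bounded and every factor has degree and weight at least $-1$.
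\end{proof}

\begin{lem}\label{lem:exact}
For each $t$, the complex $F[b_t^{-1}]$ is exact.
\end{lem}

\begin{proof}
We may take $t=1$. Put $B'=B[b_1^{-1}]$. Filter $F[b_1^{-1}]$ by the total degree in the generators other than $b_1,\ldots,b_N$, counting each $a_t^{-1}$ as $-1$. By Lemma \ref{lem:count}, this filtration is finite in each homological degree. The associated graded differential $\delta$ consists of the terms of $\bar d$ that contain a factor $b(v)$. By \eqref{eqn:MC},
\[
\delta\,y_j(\omega)=\pm j\,y_j(\iota_b\omega),
\]
where $\iota_b$ is contraction with the $B'$-linear form $v\mapsto b(v)$ on $B'\otimes V$. Since $y_{-1}(1)=0$, we have $\delta a(v)=0$. As $-k\leq0$, it suffices to show that the $\delta$-homology of the whole module $J\otimes\cU[b_1^{-1}]$ lies in positive weights.

The kernel $P$ of the form $b$ is a free $B'$-module with basis $w_t=v_t-(b_t/b_1)v_1$, $2\leq t\leq N$. We have
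\[
B'\otimes\Lambda^lV=\Lambda^lP\oplus (v_1\wedge\Lambda^{l-1}P),\qquad \iota_b(v_1\wedge\eta)=b_1\eta\quad(\eta\in\Lambda P).
\]
After this linear change of variables, the generators of $\cA[b_1^{-1}]$ over $B'$ fall into four groups.
\begin{enumerate}
\item The pairs $y_j(v_1\wedge\eta)$, $y_j(\eta)$, where $\eta$ is a basis monomial of $\Lambda P$, and either $j\geq1$, or $j=-1$ and $\eta\in\Lambda^{\geq2}P$. Here $\delta$ sends the first member to a unit times the second.
\item The cycles $y_0(\omega)$ with $\omega\in\Lambda^{\geq2}V$.
\item The pairs $\xi_t=y_{-1}(v_1\wedge w_t)$, $a(w_t)$ for $2\leq t\leq N$, with $\delta\xi_t=\pm b_1a(w_t)$.
\item The cycle $a_1$.
\end{enumerate}
Local cohomology commutes with flat base change and depends only on the ideal. So $B'\otimes J$ has a basis of monomials in $a_1,a(w_2),\ldots,a(w_N)$ with all exponents negative. Our complex is thus a tensor product over $B'$ of complexes corresponding to the four groups.

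Each pair in (1) generates an algebra with homology $B'$, in weight $0$. The generators in (2) have weight $0$. For a pair in (3), multiplication by $a(w_t)$ is surjective on the span of its negative powers, with kernel spanned by $a(w_t)^{-1}$. So the homology is spanned by $\xi_t\,a(w_t)^{-1}$, which also has weight $0$. Finally, (4) contributes the elements $a_1^{-r}$ with $r\geq1$, of weight $r$.

All these complexes split over $B'$. By the K\"unneth formula, the total homology lies in weights at least $1$.
\end{proof}

\begin{prop}\label{prop:fixedN}
Let $\dim V=N\geq2$. Then $H_i(K_n)=0$ whenever
\[
n>\max\{\,i+k+N-1,\ \ 3i+3N-k+3\,\}.
\]
\end{prop}

\begin{proof}
Since $n-k-i>N-1=\dim\PP$, the third term of \eqref{eqn:LES} vanishes. By \eqref{eqn:FK}, it remains to show that $H_{i+N}(F^{(n)})=0$.

We apply Lemma \ref{lem:Cech} to the complex $F$ of $B$-modules. By Lemma \ref{lem:exact}, the complex $\widetilde F$ on $\operatorname{Proj}B$ is exact, so its hypercohomology vanishes. Hence $H_{i+N}(F^{(n)})$ is a subquotient of
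\[
H^{N-1}\big(\operatorname{Proj}B,\ \widetilde F_{i+2N}(n)\big).
\]
By Lemma \ref{lem:count}, the sheaf $\widetilde F_{i+2N}(n)$ is a sum of line bundles $\cO(n-m)$ with
\[
m\leq3(i+2N)-2N-k+3=3i+4N-k+3 .
\]
Our assumption gives $n-m>-N$, so these bundles have no cohomology in degree $N-1$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the irreducible $S_n$-module of type $\lambda$ occurs in $T^k_i(n)$. By Theorem \ref{thm:BWB}, one of the alternatives of Proposition \ref{prop:shapes} holds.

Assume that (c) holds, and take $V$ of dimension $N=2i-k+3\geq3$. Then $\Sch_\lambda V\neq0$, so $H_i(K_n)\neq0$ by \eqref{eqn:TK}. Since $i\geq k$, the second entry of the maximum in Proposition \ref{prop:fixedN} is the larger one. Therefore
\[
n\leq3i+3(2i-k+3)-k+3=9i-4k+12 .
\]
Taking (a) and (b) into account, we obtain in every case
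\[
n\leq\max\Big\{\,2i+2k,\ \ \frac{7i+k+7}{2},\ \ 9i-4k+12\,\Big\}.
\]
The right-hand side is at most $9i+2k+12$, and it equals $9i+8$ when $k=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFPRW}
Yu.~Berest, G.~Felder, S.~Patotski, A.~C.~Ramadoss, and T.~Willwacher,
\emph{Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism},
J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem{DMS}
V.~Dotsenko, F.~Mashurov, and B.~Sartayev,
\emph{Invariant operations on vector fields on the line are Lie polynomials},
arXiv:2611.11900.

\bibitem{FF}
B.~L.~Feigin and D.~B.~Fuchs,
\emph{Homology of the Lie algebra of vector fields on the line},
Funct. Anal. Appl. \textbf{14} (1980).

\bibitem{FKK}
B.~Feigin, A.~Kanel-Belov, and A.~Khoroshkin,
\emph{On finite dimension of homology of subalgebras of vector fields},
preprint, 2022.

\bibitem{Fre}
B.~Fresse,
\emph{Modules over operads and functors},
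Lecture Notes in Math., vol.~1967, Springer, 2009.

\bibitem{KKM}
A.~A.~Kirillov, M.~L.~Kontsevich, and A.~I.~Molev,
\emph{Algebras of intermediate growth},
Selecta Math. Soviet. \textbf{9} (1990).

\bibitem{LV}
J.-L.~Loday and B.~Vallette,
\emph{Algebraic operads},
Grundlehren Math. Wiss., vol.~346, Springer, 2012.

\bibitem{Raz}
Yu.~P.~Razmyslov,
\emph{Identities of algebras and their representations},
Transl. Math. Monogr., vol.~138, Amer. Math. Soc., 1994.

\bibitem{Tel}
C.~Teleman,
\emph{The quantization conjecture revisited},
Ann. of Math. (2) \textbf{152} (2000).

\bibitem{Wey}
J.~Weyman,
\emph{Cohomology of vector bundles and syzygies},
Cambridge Tracts in Math., vol.~149, Cambridge Univ. Press, 2003.

\end{thebibliography}

\end{document}
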